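\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{thmprime}{Theorem 1$'$}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{A logarithmic bound for combinatorial lines of length three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subset of $\{0,1,2\}^n$ without combinatorial lines has density $O((\log n)^{-c})$, where $c>0$ is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the density Hales--Jewett theorem for three letters holds with a bound involving a single exponential.

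We first fix the terminology. Write $[n]=\{1,\dots,n\}$, and identify a word in $\{0,1,2\}^n$ with the pair $(U,V)$ of the sets of positions of its $1$'s and its $2$'s. A \emph{combinatorial line} is a triple of words
\begin{equation}
(U,V),\qquad (U\cup D,V),\qquad (U,V\cup D),
\end{equation}
where $U,V,D\subseteq[n]$ are pairwise disjoint and $D\neq\emptyset$. Furstenberg and Katznelson \cite{FK} proved that a set of density $\delta$ contains such a line once $n$ is large in terms of $\delta$. Our main result is the following estimate for $n$.

\begin{thm}\label{t1}
There is an absolute constant $C$ such that for every $0<\delta\le 1/2$ and every $n\ge\exp(\delta^{-C})$, every $A\subseteq\{0,1,2\}^n$ with $|A|\ge\delta3^n$ contains a combinatorial line.
\end{thm}

Applied to the random set of words whose events occur, it takes the following form.

\begin{thmprime}
Let $\delta,n$ be as in Theorem \ref{t1}, and let $A_w$, $w\in\{0,1,2\}^n$, be events of probability at least $\delta$ in a probability space. Then the three events indexed by some combinatorial line have an intersection of positive probability.
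\end{thmprime}

Taking the events to be translates of one set, we obtain corners with restricted differences.

\begin{cor}
Let $\delta,n$ be as in Theorem \ref{t1}, and let $g_1,\dots,g_n$ belong to a finite abelian group $G$. Then every subset of $G\times G$ of density at least $\delta$ contains points $(x,y)$, $(x+d,y)$, $(x,y+d)$ with $d=\sum_{i\in D}g_i$ for some nonempty $D\subseteq[n]$.
\end{cor}

The first effective bound for the density of a line-free set was $O((\log^*n)^{-1/2})$, due to Polymath \cite{P1}; a simpler combinatorial proof of the theorem is in \cite{DKT1}. The best published bound known to us is $O((\log\log\log\log n)^{-c})$, due to Bhangale, Khot, Liu and Minzer \cite{BKLM}. Theorem \ref{t1} removes three of these four logarithms. For general alphabets, primitive recursive bounds have been announced by Shelah \cite{Sh}. We do not expect Theorem \ref{t1} to be optimal: the best known examples \cite{P2} have density $\exp(-O(\sqrt{\log n}))$.

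We close with some remarks on the proof. Its starting point is the concentration inequality of Dodos, Kanellopoulos and Tyros \cite{DKT2}, which isolates one step of the argument in \cite{DKT1} and has polynomial constants. We build the entire passage to a subspace from estimates of this kind, so that the dimension drops only from $m$ to a fixed power of $m$. The arithmetic difficulty is left to the corners theorem of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}, which we use as a black box.

It is then essential to make only $O(\log(1/\delta))$ passages. We measure progress by entropy, as in \cite{Tao,Fox}, and compare a coarse approximation with a fine one, as in \cite{AFKS}. With so few steps, the two approximations agree only up to a constant relative error. The corners theorem supplies very few configurations, and all of them could lie in the exceptional set. The main point of the argument, Claim \ref{c17}, is to exclude this. We do so with a stopping time along a random path, in the spirit of Lenglart's inequality \cite{Len}.

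\section{Estimates for entropy, Poisson multisets and corners}

Logarithms are natural, $H$ and $I$ denote entropy and mutual information, and $\|p-q\|$ is the $\ell_1$ distance between two laws. A variable has \emph{length} $L$ if it ranges over a set of size at most $e^L$. We use Pinsker's inequality $\|p-q\|^2\le2D(p\|q)$ and, for laws of length $L$, the estimate
\begin{equation}\label{cont}
|H(p)-H(q)|\le L\|p-q\|+O(\|p-q\|^{1/2}).
\end{equation}
Let $f$ be $\{0,1\}$-valued. If the law of $(f,\xi)$ changes by $\gamma$, then $\E(f\mid\xi)$ changes by $O(\gamma)$ in $L_1$, and so $H(f\mid\xi)$ changes by $O(\sqrt\gamma)$. If $\xi'$ determines $\xi$, and $g=\E(f\mid\xi)$, $h=\E(f\mid\xi')$, then
\begin{equation}\label{gain}
H(f\mid\xi)-H(f\mid\xi')\ge\E\frac{(h-g)^2}{2(h+g)}\ge\frac{\|h-g\|_{L_1}^2}{4\,\E f}.
\end{equation}
The following standard fact is the entropy counterpart of the inequality in \cite{DKT2}.

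\begin{lem}\label{l3}
Let $\xi_1,\dots,\xi_n$ be independent and identically distributed. Let $\zeta$ have length $L$, and assume that its conditional law given $\xi_1,\dots,\xi_n$ is a symmetric function of them. Then for $i\in[n]$ we have $I(\zeta;\xi_1,\dots,\xi_i)\le2Li/n$. Hence, conditioning on $\xi_1,\dots,\xi_i$ changes the law of $\zeta$ by at most $2\sqrt{Li/n}$ on average.
\end{lem}

\begin{proof}
There are at least $n/(2i)$ disjoint blocks of $i$ variables. They carry equal information about $\zeta$ and, by independence, the total is at most $L$.
\end{proof}

Let $\cM_m=\{0,1,2,\dots\}^m$ be the additive semigroup of multisets on $[m]$. Under the law $\Poi_m(\lambda)$ the multiplicities are independent Poisson variables of mean $\lambda/m$. The next lemma is a second moment estimate of the type used for spread measures in \cite{MNSZ}.

\begin{lem}\label{l4}
Let $a=(a_i)_{i\in I}$ be a random family of points of $[m]$, indexed by a random set $I\subseteq[r]$, with $\PP(J\subseteq I,\ a_J=b)\le(e/m)^{|J|}$ for all $J\subseteq[r]$ and $b\in[m]^J$. Then adding $a$ to an independent sample of $\Poi_m(\lambda)$ changes its law by $O(r/\sqrt\lambda)$.
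\end{lem}

\begin{proof}
Set $\mu=\lambda/m$, and write $(k)_j$ for the falling factorial. Adding a fixed multiset with multiplicities $j_x$ gives a law with density $W\mapsto\prod_x(W_x)_{j_x}/\mu^{j_x}$. We have $\E(W_x)_j(W_x)_l=\mu^{j+l}\sum_i\binom ji\binom li i!\,\mu^{-i}$. So the inner product of the densities of two families is the sum of $\mu^{-|M|}$ over all partial matchings $M$ between them which join equal points. The density of the mixture therefore has second moment at most
\[
\sum_i\binom ri^2i!\,(e/\lambda)^i\le\exp(er^2/\lambda),
\]
and the result follows from the Cauchy--Schwarz inequality.
\end{proof}

The only deep result that we need is the following.

\begin{prop}[\cite{JLLOS}]\label{p5}
There is $c>0$ such that for every finite abelian group $G$, a subset of $G\times G$ containing no triple $(x,y),(x+d,y),(x,y+d)$ with $d\ne0$ has density at most $\exp(-c(\log|G|)^c)$.
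\end{prop}

For us, a \emph{corner} $\gamma=(u,v,d)$ has side $d>0$ and points $\gamma_0=(u,v)$, $\gamma_1=(u+d,v)$, $\gamma_2=(u,v+d)$. Let $N_0(\eta)$ be the least integer such that for $N\ge N_0(\eta)$ every corner-free subset of $[N]^2$ has at most $\eta N^2$ points. A single row shows that $N_0(\eta)\ge1/\eta$. To fix the sign of $d$, intersect a set with a random reflection of itself; then embed $[N]$ in $\mathbb Z/2N\mathbb Z$. Proposition \ref{p5} gives
\begin{equation}\label{corners}
\log N_0(\eta)\le(\log(4/\eta))^{O(1)}.
\end{equation}

\begin{lem}\label{l6}
Let $N\ge N_0(\eta)$ and $F\colon[N]^2\to[0,1]$. There are weights $w_\gamma\in[0,1]$ on the corners in $[N]^2$ such that $\sum_{\gamma\ni p}w_\gamma\le F(p)$ for every $p$, and $3\sum_\gamma w_\gamma\ge\sum_pF(p)-\eta N^2$.
\end{lem}

\begin{proof}
Maximize $\sum w_\gamma$ over nonnegative weights satisfying the first condition. The points where this condition is strict form a corner-free set.
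\end{proof}

\section{Interchangeable atoms}

A \emph{system} of dimension $m$ and length $L\ge1$ consists of three \emph{labels} $X,Y,Z$, which are functions of length $L$ on $\cM_m$, and a function $f\colon\cM_m^2\to\{0,1\}$ such that
\begin{equation}\label{free}
f(U,V)\,f(U+D,V)\,f(U,V+D)=0\quad\text{whenever }D\neq0.
\end{equation}
At a point $(U,V)$ the labels are read as $X(U)$, $Y(V)$ and $Z(U+V)$. Set $\lambda_1=m^{1/10}$ and $\lambda_2=m^{1/3}$. The \emph{Poisson point} of dimension $m$ is a pair $(U_*,V_*)$ of independent samples of $\Poi_m(\lambda_1)$ and $\Poi_m(\lambda_2)$. Evaluating the system at this point, we define
\begin{equation}\label{pot}
\alpha=\E f,\qquad \cH=H(f\mid X,Y)+H(f\mid Y,Z)+H(f\mid X,Z)+H(f\mid X,Y,Z).
\end{equation}

In this section and the next, $R$ is a large integer and $K$ is a large absolute integer constant. We set
\begin{equation}
\kappa=R^{-K},\quad r=\kappa^{-3},\quad M_1=\kappa^{-10},\quad M_2=\kappa^{-30},\quad m=\kappa^{-1000},
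\end{equation}
and we fix a system of dimension $m$ and length $L\le R$. A quantity is \emph{negligible} if it is $O(R^a\kappa^b)$ for absolute constants $a,b>0$ not depending on $K$. We choose $K$ last, so that each of the finitely many negligible bounds below is $O(R^{-4})$.

We begin by finding a law on small multisets whose samples have, on average, the same effect on the labels. The removal of a common part $B$ is modelled on the passage to a spread family in the sunflower problem \cite{ALWZ}.

\begin{lem}\label{l7}
There is a random pair $(B,\nu)$, with $B\in\cM_m$ and $\nu$ a finitely supported law on $\cM_m$, which is independent of $(U_*,V_*)$ and has the following properties.
\begin{enumerate}
\item[(i)] The laws of $U_*+B$ and $U_*$ differ negligibly, and $\nu(\{0\})=0$ except with negligible probability.
\item[(ii)] For each value of $\nu$, adding a sample of $\nu$ changes $\Poi_m(\lambda)$ by $O(r/\sqrt\lambda)$.
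\item[(iii)] For each value of $(B,\nu)$, if $a\sim\nu$, $\theta$ takes finitely many values and $(a,\theta)$ is independent of $(U_*,V_*)$, then
\[
I\big(X(U_*+B+a);\theta\mid U_*\big)+I\big(Z(V_*+B+a);\theta\mid V_*\big)\le\kappa H(\theta).
\]
\end{enumerate}
\end{lem}

\begin{proof}
A \emph{cell} is a pair $(I,\sigma)$, where $I\subseteq[r]$ and $\sigma$ is a law on $[m]^r$ under which the coordinates in $I$ are constant. With $a\sim\sigma$ viewed as a multiset, its \emph{cost} is
\[
H\big(X(U_*+a)\mid U_*\big)+H\big(Z(V_*+a)\mid V_*\big)+\kappa\big[(r-|I|)\log m-H(\sigma)+|I|\big].
\]
Write the uniform law on $[m]^r$ as a finite mixture of cells with least average cost. The minimum exists by compactness and Carath\'eodory's theorem, and it is at most $2L$. Choose a cell from this mixture. Let $B$ be the multiset of its constant coordinates, and let $\nu$ be the law of the multiset of the others.

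The bracket is at least $|I|$, so $\PP(|I|=r)\le2L/(\kappa r)$. Also, $B$ is a subfamily of a uniformly distributed $r$-tuple. Thus Lemma \ref{l4} gives (i).

Splitting a cell according to $\theta$ lowers the first two terms of the cost by the left side of (iii), and raises the bracket by at most $H(\theta)$. Minimality gives (iii).

Finally, let $J\cap I=\emptyset$, let $\rho=\sigma(a_J=b)>0$, and let $\pi$ be $\sigma$ conditioned on $a_J=b$. For small $y>0$ write $\sigma=y\pi+(1-y)\pi'$, and split the cell into $(I\cup J,\pi)$ and $(I,\pi')$. By concavity the first two terms do not increase on average, while the bracket changes by
\[
y\big(|J|-|J|\log m+\log(1/\rho)\big)+O(y^2).
\]
Hence $\rho\le(e/m)^{|J|}$, and Lemma \ref{l4} gives (ii).
\end{proof}

Fix a value of $(B,\nu)$ with $\nu(\{0\})=0$, and replace $f,X,Z$ by $f(\cdot+B,\cdot)$, $X(\cdot+B)$, $Z(\cdot+B)$. Samples of $\nu$ are called \emph{atoms}, and they are \emph{fresh} if they are independent of each other and of all previous choices. A \emph{state} consists of a multiset on $[m]$, its \emph{base}, and an unordered list of atoms. States are added componentwise. The functions $f,X,Y,Z$ are applied to a state by summing its base and its atoms.

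A \emph{standard state of type $i\in\{1,2\}$} has base distributed as $\Poi_m(\lambda_i)$ and an independent Poisson number, with mean $M_i$, of fresh atoms. A \emph{standard point} is an independent pair of standard states of types $1$ and $2$. By Lemma \ref{l7}(ii), the sum of the base and the atoms of a standard state of type $i$ has law negligibly far from $\Poi_m(\lambda_i)$.

A random state $A$ is \emph{small} for a standard state $W$ if adding up to $1/\kappa$ independent copies of $A$ changes the law of $W$ negligibly. Shifting a Poisson variable of mean $M$, or its mean, by $j$ changes its law by $O(j/\sqrt M)$. This gives the following facts, which we use freely.
\begin{itemize}
\item A list of at most $R^{50}$ fresh atoms is small for both types. Its sum with a standard state of type $1$ is small for type $2$.
\item If we remove at most $R^{50}$ uniformly chosen atoms from a standard state then, up to negligible error in the joint law, the remainder is standard and the removed atoms are fresh.
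\end{itemize}

A \emph{channel} $\Lambda$ assigns a law on a fixed finite set to every state. We write $\Lambda(W)$ both for this law and for a sample of it, drawn independently at each use.

\begin{lem}\label{l8}
If $\Lambda$ has length $R^4$ and $A$ is small for $W$, then $\E_A\|\E_W\Lambda(W+A)-\E_W\Lambda(W)\|$ is negligible.
\end{lem}

\begin{proof}
Apply Lemma \ref{l3} to $\Lambda(W+A_1+\dots+A_{1/\kappa})$, where the $A_j$ are independent copies of $A$.
\end{proof}

In the next lemma, and again in Section 4, we consider two cases:
\begin{equation}\label{cases}
\Lambda=X\text{ and $W$ is standard of type }1,\quad\text{or}\quad\Lambda=Z\text{ and $W$ is standard of type }2.
\end{equation}
The lemma strengthens Lemma \ref{l7}(iii) by letting $\theta$ depend on part of the argument of $\Lambda$.

\begin{lem}\label{l9}
Assume \eqref{cases}. Let $A$ be small for $W$, let $a$ be a fresh atom, and let $\theta$ have length $R^3$, with $(A,a,\theta)$ independent of $W$. Then $I(\Lambda(W+A+a);\theta\mid W,A)$ is negligible.
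\end{lem}

\begin{proof}
Let $(A_j,\theta_j)$ and $(A'_j,\theta'_j)$, $j\ge1$, be copies of $(A,\theta)$ which are conditionally independent given $a$. All information quantities in this proof are conditioned on $W$ and on all $A_j,A'_j$. Set $s=\lceil\kappa^{-1/3}\rceil$ and $\zeta=\Lambda(W+A_1+\dots+A_s+a)$. Since $A$ is small, it suffices to bound $I(\zeta;\theta_j)$ for one $j\le s$.

The numbers $H_n=H(\theta_{n+1}\mid\theta_{\le n})$ are nonincreasing and lie in $[0,R^3]$. Choose $n<s^2$ with $H_n-H_{n+s}\le R^3/s$, and set $\theta'=(\theta'_1,\dots,\theta'_n)$. By the chain rule, some $j\le s$ satisfies $I(\zeta;\theta_j\mid\theta',\theta_{<j})\le L/s$. Now
\[
I(\zeta;\theta_j)\le I(\zeta;\theta')+I(\theta_{<j};\theta_j\mid\theta')+I(\zeta;\theta_j\mid\theta',\theta_{<j}).
\]
The middle term equals $H_n-H_{n+j-1}\le R^3/s$. Given the $A'_l$, the pair $(a,\theta')$ is independent of $W+A_1+\dots+A_s$. So by Lemma \ref{l7}(iii), the first term is at most $\kappa s^2R^3$ plus a negligible error. All three terms are negligible.
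\end{proof}

\section{Labels along random paths}

Set $T=R^{40}$ and $t_0=R^{30}$. Fix integers $t\in(T,2T]$ and $N$ with $(2N+1)L\le R$. A \emph{step} is a list of $t$ atoms. A \emph{path through $W$ at time $u$} is a sequence of states $W_0,\dots,W_{2N}$ with $W_u=W$. From time $u$ we move forward by adding fresh steps, and backward by removing uniformly chosen steps. (The negligible event that too few atoms are present may be treated arbitrarily.) Reading $X$ along the path defines a channel
\[
\wt X(W)=\big(X(W_0),\dots,X(W_{2N})\big)
\]
of length $R$. We define $\wt Y$ and $\wt Z$ likewise. The time $u$ is suppressed, and all estimates are uniform in it.

For a channel $\Lambda$ and $j>0$, let $P^j\Lambda(W)$ be the average of $\Lambda$ after adding $j$ fresh atoms to $W$. Let $P^{-j}\Lambda(W)$ be its average after removing $j$ uniformly chosen atoms.

\begin{lem}\label{l10}
Let $\Lambda$ be a channel of length $R$, let $W$ be standard, and let $F,F'$ be lists of $t_0$ fresh atoms. Then
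\[
\E\|P^{\pm t}\Lambda(W+F)-P^{\pm t}\Lambda(W+F')\|=O(R^{-4}).
\]
\end{lem}

\begin{proof}
For the sign $+$, condition on $W$ and apply Lemma \ref{l3} to the $t+t_0$ added atoms. Both laws are within $O(\sqrt{Rt_0/t})$ of $P^{t+t_0}\Lambda(W)$ on average. For the sign $-$, condition on $W^+=W+F+F'$. The $t+t_0$ atoms removed from $W^+$ are independent uniform draws, up to negligible error. So Lemma \ref{l3} compares both laws with $P^{-t-t_0}\Lambda(W^+)$.
\end{proof}

\begin{lem}\label{l11}
Let $\Lambda,W,A,a$ be as in Lemma \ref{l9}. Set $k=P^{t_0}\Lambda$ and $\bar k=P^1k$. If $\cE$ is an event and $(A,a,\one_\cE)$ is independent of $W$ then, up to a negligible additive error,
\[
\E\big[\one_\cE\,\|k(W+A+a)-\bar k(W+A)\|^2\big]\le 8\,\PP(\cE)L/t_0.
\]
\end{lem}

\begin{proof}
Let $k_\cE$ be the average of $k(W+A+a)$ given $W$, $A$ and the event $\cE$. By Lemma \ref{l9} with $\theta=\one_\cE$, absorbing the $t_0$ extra atoms into $W$, the quantity $\E[\one_\cE\|k_\cE-\bar k(W+A)\|]$ is negligible. By Pinsker's inequality and \eqref{cont}, up to negligible errors the left side is therefore at most
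\[
2\,\E\big[\one_\cE\|k(W+A+a)-k_\cE\|^2\big]\le4\,\E\big[\one_\cE\big(H(\bar k(W+A))-H(k(W+A+a))\big)\big].
\]
After division by $L$, both entropies are $[0,1]$-valued functions of a state, and so define two-valued channels. By Lemma \ref{l8}, the right side is negligibly far from
\[
4\,\PP(\cE)\big(\E H(\bar k(W))-\E H(k(W+a))\big).
\]
The last bracket is the information, given $W$, between $a$ and a sample of $k(W+a)$. By Lemma \ref{l3} it is at most $2L/t_0$.
\end{proof}

We can now show that a step shared by many paths cannot be detected from their labels. Set $q=R^2$.

\begin{prop}\label{p12}
Assume \eqref{cases}. Let $A_0=0$ if $\Lambda=X$, and let $A_0$ be standard of type $1$ if $\Lambda=Z$. Let $W^1,\dots,W^q$ be independent copies of $W$, independent of $A_0$, and let $D,D^1,\dots,D^q$ be fresh steps. Then the law of
\[
\Big(A_0,\ \big(W^l,\ \wt\Lambda(W^l+A_0+D)\big)_{l\le q}\Big)
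\]
changes by $O(1/R)$ when $D$ is replaced by $D^l$ in the $l$-th label for every $l$.
\end{prop}

\begin{proof}
Let $\theta$ have length $R^3$, with $(A_0,D,\theta)$ independent of $W$. We will show that the law of
\begin{equation}\label{blind}
\big(W,A_0,\theta,\wt\Lambda(W+A_0+D)\big)
\end{equation}
changes by $O(R^{-3})$ when $D$ is replaced by a fresh step in the last entry. The proposition follows by applying this for $l=q,\dots,1$, conditionally on $W^1,\dots,W^{l-1}$, with $\theta$ the first $l-1$ labels.

Except with negligible probability, the backward moves remove only atoms of $W$. So we may take the path to be $(W_l+A_0+D)_l$, where $(W_l)$ is a path through $W$. Write $D=D^\circ+F$, where $F$ consists of the last $t_0$ atoms.

First we give each time its own copy of $F$. Work outward from time $u$ in both directions. Given the state at the current time, the labels further out have a law of the form $P^{\pm t}\Lambda'$. By Lemma \ref{l10}, we may replace the copy of $F$ in all of them by one new fresh copy, at cost $O(R^{-4})$. After $2N$ such moves, the original $F$ occurs only in the label at time $u$. There we replace its atoms by fresh ones, starting from the last. Each replacement has negligible cost by Lemma \ref{l9}, applied with $A$ the sum of $A_0$, $D^\circ$ and the earlier atoms of $F$. Thus, at total cost $O(R^{-3})$, the labels become conditionally independent samples of $k(W_l+A_0+D^\circ)$, where $k=P^{t_0}\Lambda$.

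Next we replace the atoms $a_1,a_2,\dots$ of $D^\circ$ by fresh ones, again starting from the last. At stage $j$ set $A=A_0+a_1+\dots+a_{j-1}$, and let $\pi_j$ be the law of $a_j$ given $(A_0,a_{<j},\theta)$. The chain rule gives $\sum_j\E D(\pi_j\|\nu)\le R^3$, and so
\begin{equation}\label{tilt}
\sum_j\E\|\pi_j-\nu\|\le\sqrt{2R^3t}.
\end{equation}
Absorb the atoms already replaced into the states $W_l$, condition on these states, and put $\Delta_l(a)=k(W_l+A+a)-\bar k(W_l+A)$. Expand the product of the laws $k(W_l+A+a)$ to first order in the $\Delta_l(a)$. Telescoping twice shows that the remainder has norm at most $\sum_{l<l'}\|\Delta_l(a)\|\,\|\Delta_{l'}(a)\|$. Hence stage $j$ costs at most
\[
\sum_l\E\Big\|\int\Delta_l\,d\pi_j\Big\|+(2N+1)\sum_l\E\int\|\Delta_l\|^2\,d|\pi_j-\nu|.
\]
The first sum is negligible by Lemma \ref{l9}. Since $\E(\pi_j\mid A_0,a_{<j})=\nu$, the measure $\E(|\pi_j-\nu|\mid A_0,a_{<j})$ has density at most $2$ with respect to $\nu$. Half of this density is the conditional probability of an event to which Lemma \ref{l11} applies. So, up to negligible errors, the second term is $O(R^2t_0^{-1}\,\E\|\pi_j-\nu\|)$. By \eqref{tilt}, the total over $j$ is $O(R^{-3})$.
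\end{proof}

Let $(U,V)$ be a standard point, and let $\Phi$ be a $[0,1]$-valued function of three variables of length $R$. Define vectors indexed by $\xi$ as follows:
\begin{align*}
G_1(U)_\xi&=\E\big[\Phi(\xi,\wt Y(V),\wt Z(U+V))\mid U\big],\\
G_2(V)_\xi&=\E\big[\Phi(\wt X(U),\xi,\wt Z(U+V))\mid V\big],\\
G_0(S)_\xi&=\E\big[\Phi(\wt X(U),\wt Y(V),\xi)\mid U+V=S\big].
\end{align*}
The next proof uses random sampling in the manner of Croot and Sisask \cite{CS}.

\begin{prop}\label{p13}
Let $W$ be $U+V$, $U$ or $V$ according as $i=0,1$ or $2$, and let $D,D'$ be fresh steps. Then
\[
\E\|G_i(W+D)-G_i(W+D')\|_\infty=O(R^{-1/4}).
\]
\end{prop}

\begin{proof}
We write $\approx$ for an expected $\ell_\infty$ distance of $O(R^{-1/4})$. By Hoeffding's inequality and a union bound over the at most $e^R$ coordinates, an average of $q$ independent vectors with entries in $[0,1]$ is $\approx$ its mean.

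\emph{The case $i=1$.} Take independent copies $V^l$ of $V$. Then
\[
G_1(U+D)\approx\frac1q\sum_l\Phi\big(\cdot,\wt Y(V^l),\wt Z(V^l+U+D)\big).
\]
With independent steps $D^l$ in place of $D$, this average is $\approx\E_DG_1(U+D)$. By Proposition \ref{p12} with $\Lambda=Z$ and $A_0=U$, the same holds with the common step.

\emph{The case $i=2$.} Put $V^+=V+D+D'$. Take independent copies $U^l$ of $U$, and set
\[
x_l=\wt X(U^l+D),\qquad x'_l=\wt X(U^l+D'),\qquad z_l=\wt Z(U^l+V^+).
\]
By Lemma \ref{l8}, we may replace $U$ by $U+D'$ in the definition of $G_2(V+D)$. Therefore
\[
G_2(V+D)\approx\frac1q\sum_l\Phi(x'_l,\cdot,z_l),\qquad G_2(V+D')\approx\frac1q\sum_l\Phi(x_l,\cdot,z_l),
\]
and it remains to compare these averages. Given the $U^l$, the tuple $(z_l)$ is the output of a channel of length $R^3$ at $V^+$. By Lemma \ref{l8}, we may generate it from a standard state independent of $(D,D')$. By Proposition \ref{p12}, we may then use independent steps in all the $x_l$ and $x'_l$. Conditionally on the new state, both averages now have independent terms and the same mean.

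\emph{The case $i=0$.} Put $S=U+V$ and
\[
\Psi(S,D)=\E\big[\Phi(\wt X(U+D),\wt Y(V),\cdot)\mid S,D\big].
\]
Up to negligible error, $U+D$ is standard and $D$ is a uniformly chosen step of it. Condition on $S+D$, on the base of $U+D$ and on its number of atoms. Since $M_1^2/M_2$ is negligible, these atoms are then independent uniform draws from those of $S+D$, up to negligible error, and $D$ consists of the first $t$ draws. By Lemma \ref{l3}, we get $\Psi(S,D)\approx G_0(S+D)$.

Now take $q$ copies $(U^l,V^l)$ of $(U,V)$, conditionally independent given $S$. The expected number of points and atoms of $S$ assigned to two of the $U^l$ is $O(q^2\lambda_1^2/\lambda_2+q^2M_1^2/M_2)$, which is negligible. By Poisson splitting, the $U^l$ are thus independent up to negligible error. We have
\[
\Psi(S,D)\approx\frac1q\sum_l\Phi\big(\wt X(U^l+D),\wt Y(V^l),\cdot\big),
\]
and $D$ is independent of $S$ and of all these copies. As in the first case, Proposition \ref{p12}, now with $\Lambda=X$, gives $\Psi(S,D)\approx\E_D\Psi(S,D)$.
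\end{proof}

Draw independent paths through $U$, $V$ and $U+V$, and read $X$, $Y$ and $Z$ along them. Given $i\in\{0,1,2\}$, call the path through $U+V$, $U$ or $V$, respectively, \emph{active}. Let $F_d$ be its state $d$ steps from the start, forward if $i=0$ and backward otherwise. The \emph{near side} of $F_d$ is the side of the active path which contains the start. To \emph{redraw} it is to generate that side anew from $F_d$.

\begin{cor}\label{c14}
Let $d\le N$. Let $\zeta$ be the output of a channel at $F_d$, let $\chi$ be the labels on the near side, and assume that $(\zeta,\chi)$ has length $R$. Then redrawing the near side changes the joint law of $\zeta$, $\chi$ and the labels of the two inactive paths by $O(NR^{-1/4})$.
\end{cor}

\begin{proof}
We may write $(\zeta,\chi)=\xi(F_d,D)$, a randomized function of $F_d$ and of the sequence $D$ of the $d$ steps joining it to the start. Let $D'$ be the redrawn steps, and let $\Phi$ be a test function.

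If $i=1,2$ then, up to negligible error, $F_d$ is standard and $D,D'$ are fresh. By the symmetry between $D$ and $D'$, the expectations of $\Phi$ before and after redrawing are
\[
\E\,G_i(F_d+D)_{\xi(F_d,D)}\quad\text{and}\quad\E\,G_i(F_d+D')_{\xi(F_d,D)}.
\]
Apply Proposition \ref{p13} $d$ times. If $i=0$, the same formulas hold with $F_d-D$ and $F_d-D'$. Up to negligible error we have $F_d=W+D+D'$, with $W$ distributed as $U+V$ and $D,D'$ fresh. So Proposition \ref{p13} applies again.
\end{proof}

\section{Proof of Theorem \ref{t1}}

The theorem follows by iterating the next proposition. The quantities $\alpha$ and $\cH$ are those of \eqref{pot}.

\begin{prop}\label{p15}
There are absolute constants $c>0$ and $C_1,C_2\in\mathbb N$ with the following property. Let $0<\delta\le1/2$ and $\beta>0$, and let $N,R$ be integers with
\[
N\ge\max\{\beta,\,1/\delta,\,N_0(\delta/(4\beta))\},\qquad R\ge(NL)^{C_2}.
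\]
Assume that some system of dimension $R^{C_1}$ and length $L$ satisfies $\beta\alpha-\cH\ge\delta$. Then some system of dimension $R$ and length $N^{C_2}L+\log(R+1)$ satisfies $(\beta-c)\alpha'-\cH'\ge\delta$.
\end{prop}

\begin{proof}
Take $C_1=1000K$ and $\tau=10^{-5}$. We write $o$ for any quantity which is $O(N^aR^{-b})$ with absolute $a,b>0$. When $C_2$ is large, these quantities are smaller than any fixed power of $1/N$ that we need.

Average over the pair $(B,\nu)$ of Lemma \ref{l7}. The multisets given by a standard point, translated by $B$, then have a law negligibly far from that of the Poisson point. Conditioning on $(B,\nu)$ does not increase entropy. Hence we may fix $(B,\nu)$, with $\nu(\{0\})=0$, so that
\begin{equation}\label{start}
\beta\alpha-\cH\ge\delta-o,
\end{equation}
where from now on $\alpha$ and $\cH$ refer to the translated system at a standard point $x=(U,V)$. In particular $\alpha\ge\delta/(2\beta)$, and so $N\ge N_0(\alpha/2)\ge2/\alpha$. Set
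\[
g=\E(f\mid X,Y,Z),\quad g_0=\E(f\mid X,Y),\quad g_1=\E(f\mid Y,Z),\quad g_2=\E(f\mid X,Z).
\]
A \emph{random line of size $\ell$} consists of the points $x_0=(U,V)$, $x_1=(U+D,V)$ and $x_2=(U,V+D)$, where $D$ is a list of $\ell$ fresh atoms.

\medskip\noindent\emph{Step 1: weights on lines.}
Fix $t\in(T,2T]$. For a triple $\omega=((X_j),(Y_j),(Z_j))$ of label sequences, let $w_\gamma(\omega)$ be the weights which Lemma \ref{l6} gives for $\eta=\alpha/2$ and $F(u,v)=g(X_u,Y_v,Z_{u+v})$. For a corner $\gamma=(u,v,d)$, take a random line of size $dt$. Draw independent paths through $U$, $V$ and $U+V+D$ at times $u$, $v$ and $u+v+d$, and let $\omega_\gamma$ be their labels.

\begin{claim}\label{c16}
We have $N^{-2}\sum_\gamma\E\,w_\gamma(\omega_\gamma)\ge\alpha/6-o$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c16}]
For $p=(u,v)$, let $\omega_p$ be the labels of paths through $U$, $V$ and $U+V$ at times $u$, $v$ and $u+v$. Up to negligible error, $\omega_\gamma$ is obtained from $\omega_{\gamma_i}$ by redrawing the near side of $F_d$. By Corollary \ref{c14} their laws differ by $o$. Using sides $d=1$ to pass between neighbouring points, we see that all $\omega_p$ and $\omega_\gamma$ have the same law up to $o$. For $\omega_p$ we have $\E F(p)=\alpha$. It remains to take expectations in Lemma \ref{l6}.
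\end{proof}

\noindent\emph{Step 2: the weight carried by a point.}
Fix $i\in\{0,1,2\}$ and $p\in[N]^2$, and take the paths through $x$ which define $\omega_p$. Let $\gamma(d)$ be the corner of side $d$ whose $i$-th point is $p$; we use only those $d$ for which it lies in $[N]^2$. For each such $d$, redraw the near side of $F_d$ independently $s=\lceil1/(\tau\alpha)\rceil$ times. This gives labels $\omega^{d,1},\dots,\omega^{d,s}$. Define
\[
\Sigma_i=\frac1s\sum_{d,j}w_{\gamma(d)}(\omega^{d,j}),\qquad\cE_i=\{\Sigma_i>100\,g_i\}.
\]
Up to negligible error, $(x,\omega^{d,j})$ has the law of $(x_i,\omega_{\gamma(d)})$. So if $p$ is chosen uniformly, every $[0,1]$-valued function $\varphi$ on pairs of states satisfies
\begin{equation}\label{load}
N^{-2}\sum_\gamma\E\big[w_\gamma(\omega_\gamma)\varphi(x_i)\big]=\E[\varphi(x)\Sigma_i]+o.
\end{equation}

\begin{claim}\label{c17}
We have $\E[g_i\one_{\cE_i}]\le\alpha/100+o$. Moreover, for every such $\varphi$,
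\[
\E[\varphi(x)\Sigma_i]\le100\,\E[\varphi g_i]+\tau\alpha+\E[g\one_{\cE_i}]+o.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{c17}]
Order the terms of $\Sigma_i$ by decreasing $d$, and then by $j$. Let $\cE^{d,j}$ be the event that the terms preceding $(d,j)$ have sum greater than $100g_i$. Each term is at most $1/s$, so
\[
\Sigma_i\le100\,g_i+\frac1s+\frac1s\sum_{d,j}w_{\gamma(d)}(\omega^{d,j})\one_{\cE^{d,j}}.
\]
The function $g_i$ depends only on the inactive labels. Hence $\cE^{d,j}$ is determined by the inactive labels and by labels generated from $F_d$: those on its far side, and those of the earlier redrawings. The labels generated from $F_d$ have total length $O(sN^2L)$. By Corollary \ref{c14}, we may therefore restore the original near side:
\[
\E\big[w_{\gamma(d)}(\omega^{d,j})\one_{\cE^{d,j}}\big]=\E\big[w_{\gamma(d)}(\omega_p)\one_{\cE^{d,j}}\big]+o.
\]
Since $\cE^{d,j}\subseteq\cE_i$ and $\sum_dw_{\gamma(d)}(\omega_p)\le g(x)$, the second assertion follows. The same computation without indicators gives $\E\Sigma_i\le\alpha+o$, which implies the first.
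\end{proof}

\noindent\emph{Step 3: the new system.}
Choose a standard point $(U_0,V_0)$ and fresh atoms $b_1,\dots,b_R$. Choose also $t\in(T,2T]$ and $p\in[N]^2$ uniformly. For $W\in\cM_R$, let $b(W)$ be the corresponding list of atoms. Let $(U',V')$ be an independent Poisson point of dimension $R$, and set
\[
x'=\big(U_0+b(U'),\,V_0+b(V')\big),\qquad f'(U',V')=f(x').
\]
Atoms are nonzero, so $f'$ satisfies \eqref{free}. The multiset $U'+V'$ has a repeated element with probability $O(R^{-1/3})$. Hence $x'$ is standard up to $o$.

We now define the new labels $X',Y',Z'$. All random choices other than $(U',V')$ form the \emph{environment}. The labels have two parts.

The first part of $X'(U')$ consists of $\min\{|U'|,R\}$ and $\wt X(U_0+b(U'))$, with the time prescribed by $p$. The environment contains an independent sample of this channel for each argument. The first parts of $Y'(V')$ and $Z'(U'+V')$ are defined in the same way. In particular, the new labels determine the old ones.

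They also determine the events $\cE_i$ at $x'$. Indeed, apart from the inactive labels, $\cE_i$ involves only labels generated from $F_1$. For $i=1$, realize $F_1$ by removing $t-|U'|$ uniformly chosen atoms from $U_0$, and argue symmetrically for $i=2$. For $i=0$, realize $F_1$ by adding $t-R+|U'|+|V'|$ fresh atoms to $U_0+V_0+b_1+\dots+b_R$. In each case $(x',F_1)$ has the correct law up to $o$. For every possible value of the sizes, put a sample of $F_1$ and of the labels generated from it into the environment. Given the environment, $\cE_0$, $\cE_1$ and $\cE_2$ are then determined by $(X',Y')$, $(Y',Z')$ and $(X',Z')$, respectively.

Let $h,h_0,h_1,h_2$ be the conditional expectations of $f'$ given the environment and, respectively, $(X',Y',Z')$, $(X',Y')$, $(Y',Z')$, $(X',Z')$. The second part of the labels is added by the argument of Frieze and Kannan \cite{FrK}. Set $\varepsilon=\tau^3\alpha^4/(80N^2)$. For every environment and all $[0,1]$-valued $\phi,\psi$, we arrange that
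\begin{equation}\label{fk}
\big|\E_{U',V'}\big[(f'-h_0)\,\phi(U')\,\psi(V')\big]\big|\le\varepsilon.
\end{equation}
We require the same for $h_1$ with the arguments $V',U'+V'$, and for $h_2$ with the arguments $U',U'+V'$. If one of these conditions fails, it fails for two indicator functions. Appending them to the corresponding labels increases $\sum_i\E h_i^2$ by at least $\varepsilon^2$. So at most $3/\varepsilon^2$ bits are appended to each label, and the new system has the required length.

\medskip\noindent\emph{Step 4: counting lines.}
Given a point $x=(U,V)$, draw $(U',V')$. Select the $b_j$ uniformly without replacement from the atoms of $U$ for $j\in U'$, and from those of $V$ for $j\in V'$. Let the other $b_j$ be fresh, let $(U_0,V_0)$ be what remains of $x$, and draw the rest of the environment. Let $\bar h_i(x)$ be the resulting average of $h_i$; we use the value $0$ if $U'+V'$ has a repeated element or there are too few atoms. For standard $x$ this procedure reproduces the law of Step 3 up to $o$. Therefore
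\begin{equation}\label{bar}
\|\bar h_i-g_i\|_{L_1}\le\|h_i-g_i\|_{L_1}+o.
\end{equation}
Write $\Gamma(f_0,f_1,f_2)=\E[f_0(x_0)f_1(x_1)f_2(x_2)]$ for a random line whose size $\ell$ is uniform in $[2NT]$.

\begin{claim}\label{c18}
We have $\Gamma(\bar h_0,\bar h_1,\bar h_2)\le3\varepsilon+o$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c18}]
By \eqref{free}, we have $\Gamma(f,f,f)=0$. So it suffices to show that replacing $f$ by $\bar h_i$ in the $i$-th place costs $\varepsilon+o$, whatever $[0,1]$-valued functions occupy the other two places.

Run the above procedure at $x_i$, with one change: we select from $D$ the atoms $b_j$ with $j\notin U'+V'$ if $i=0$, those with $j\in U'$ if $i=1$, and those with $j\in V'$ if $i=2$. Given $x_i$ and $\ell$, the atoms of $D$ are fresh if $i=0$. Otherwise they are independent uniform draws from the relevant state of $x_i$, up to negligible error. Changing one of them changes the conditional average of $h_i$ given the line by at most $R/\ell$. This average thus has variance $O(R^2/\ell)$, and its mean is $\bar h_i(x_i)+o$. Since $\ell\ge\sqrt T$ except with probability $o$, we may use $h_i$ in place of $\bar h_i(x_i)$.

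Let $D^\circ$ be the unselected part of $D$. Because $\ell$ is uniform in an interval much longer than $R$, the pair $(U',V')$ is, up to $o$, independent of the environment together with $D^\circ$. Fix the latter data. If $i=0$, then $x_1$ depends only on $V'$, and $x_2$ only on $U'$. If $i=1$, then $x_0$ depends only on $V'$, and $x_2$ only on $U'+V'$. The case $i=2$ is symmetric. The claim now follows from \eqref{fk} and its two analogues.
\end{proof}

\noindent\emph{Step 5: the entropy drops.}
Assume, towards a contradiction, that
\begin{equation}\label{stable}
\|h-g\|_{L_1}\le\tau\alpha\quad\text{and}\quad\|h_i-g_i\|_{L_1}\le\tau\alpha\quad(i=0,1,2).
\end{equation}
All expectations below include the average over $t$ and $p$. By Step 3 we have $\E[h\one_{\cE_i}]=\E[h_i\one_{\cE_i}]$. So \eqref{stable} and Claim \ref{c17} give
\[
\E[g\one_{\cE_i}]\le\alpha/100+2\tau\alpha+o.
\]
Let $\varphi_i$ be the indicator of $\{\bar h_i<\tau\alpha\}$. By \eqref{bar}, we have $\E[\varphi_ig_i]\le2\tau\alpha+o$. Hence Claim \ref{c17} bounds the quantity \eqref{load}, for $\varphi=\varphi_i$, by $\alpha/50$. Together with Claim \ref{c16}, this yields
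\[
N^{-2}\sum_\gamma\E\Big[w_\gamma(\omega_\gamma)\prod_{i=0}^2\big(1-\varphi_i(x_i)\big)\Big]\ge\frac\alpha6-\frac{3\alpha}{50}-o\ge\frac\alpha{10}.
\]
Let $Q_\ell$ be the probability that a random line of size $\ell$ has $\bar h_i(x_i)\ge\tau\alpha$ for all $i$. The weights are at most $1$, and there are at most $N^2$ corners of each side. Therefore
\[
\frac\alpha{10}\le\frac1T\sum_{t=T+1}^{2T}\sum_{d=1}^NQ_{dt}\le\frac NT\sum_{\ell=1}^{2NT}Q_\ell.
\]
It follows that $\Gamma(\bar h_0,\bar h_1,\bar h_2)\ge(\tau\alpha)^3\alpha/(20N^2)=4\varepsilon$, contrary to Claim \ref{c18}.

Thus \eqref{stable} fails. By \eqref{gain} and the continuity estimates preceding it, the averages over the environment satisfy
\[
\E\alpha'=\alpha+o,\qquad\E\cH'\le\cH-\tau^2\alpha/5.
\]
Take $c=\tau^2/10$. By \eqref{start}, the average of $(\beta-c)\alpha'-\cH'$ is at least $\delta+c\alpha-o\ge\delta$. Some environment therefore gives the desired system.
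\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $A\subseteq\{0,1,2\}^n$ be line-free and of density at least $\delta$. Set
\[
\beta_0=4\log(2e/\delta)+2,\qquad J=\lceil\beta_0/c\rceil,\qquad N=\big\lceil\max\{\beta_0,\,1/\delta,\,N_0(\delta/(4\beta_0))\}\big\rceil.
\]
Let $C_3$ be a large absolute integer constant, and define $m_J=N^{C_3J}$ and $m_j=m_{j+1}^{C_1}$ for $0\le j<J$. We will show that $n<m_0^3$. Since $J=O(\log(1/\delta))$, this gives
\begin{equation}\label{final}
\log n<3C_1^JC_3J\log N\le\delta^{-O(1)}\log N,
\end{equation}
and the theorem follows from \eqref{corners}.

Suppose that $n\ge m^3$, where $m=m_0$. Overwriting a uniformly chosen coordinate by a prescribed letter changes the uniform law on words by $O(n^{-1/2})$. Choose a uniform word and $m$ independent uniform coordinates; these are distinct except with probability $m^2/n$. For disjoint sets $U,V\subseteq[m]$, overwrite the $j$-th chosen coordinate by $1$ if $j\in U$, by $2$ if $j\in V$, and by $0$ otherwise. Let $f(U,V)$ indicate whether the resulting word is in $A$, and set $f=0$ on all other pairs of multisets. By averaging, there is a choice with distinct coordinates for which $\alpha\ge\delta-O(m^{-1/3})\ge\delta/2$. This $f$ satisfies \eqref{free}. With constant labels we have $\cH\le4\alpha\log(e/\alpha)$, and so $\beta_0\alpha-\cH\ge\delta$.

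Now apply Proposition \ref{p15} with $\beta=\beta_0-cj$ and $R=m_{j+1}$, for $j=0,\dots,J-1$. All the lengths that occur are at most $N^{O(J)}\log m_0\le C_3N^{O(J)}$, where the implied constants do not depend on $C_3$. So the condition $R\ge(NL)^{C_2}$ holds throughout when $C_3$ is large. We end with a system satisfying $(\beta_0-cJ)\alpha-\cH\ge\delta$. This is impossible, because $\beta_0-cJ\le0$ and $\cH\ge0$.
\end{proof}

\section{Comments}

\subsection*{6.1}
Proposition \ref{p5} enters only through \eqref{corners}. The estimate \eqref{final} holds independently of it, and converts any bound for corners in $[N]^2$ into a bound for combinatorial lines.

\subsection*{6.2}
The gap between Theorem \ref{t1} and the examples in \cite{P2} comes essentially from the factor $C_1^J$ in \eqref{final}. A version of Proposition \ref{p15} which divided the dimension by a power of $NL$, instead of taking a root, would give density $\exp(-(\log n)^c)$. We have not proved such a version. One obstacle is that Lemma \ref{l4} conceals only about $\sqrt\lambda$ points in a Poisson multiset of mean size $\lambda$.

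\subsection*{6.3}
The argument is confined to three letters. It uses the fact that two words of a line share a single set, namely $U$, $V$ or $U\cup V\cup D$. For larger alphabets the labels would depend on several sets at once, and we know no analogue of Proposition \ref{p13}.

\end{document}
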